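\documentclass[a4paper,11pt]{amsart}
\usepackage[british]{babel}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\one}{\mathbf{1}}

\title{Discontinuities destroy invariant densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a piecewise expanding transformation of the square, with finitely many rectangular pieces and \(\cC^\infty\) branches, which has no absolutely continuous invariant probability measure.
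A second construction gives infinitely many ergodic ones.
Examples of both kinds were known for every finite order of smoothness, and the first kind is impossible when the branches are real-analytic.
The mechanism is a weighted shift carried by an infinite orbit which runs along a line of discontinuity.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The statistical study of an expanding system usually begins with an absolutely continuous invariant probability measure (a.c.i.p.).
For piecewise \(\cC^2\) expanding transformations of the interval there always is one, and only finitely many are ergodic~\cite{LY73,LiY78}.
In higher dimension the discontinuities may cut a small set faster than the dynamics expands it.
Existence is known when the expansion dominates the cutting~\cite{GB89,Saussol00,Thomine11,Liverani13}, for generic transformations~\cite{Cowieson02} and for piecewise affine transformations~\cite{Tsujii01}.
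In the plane it is also known for every piecewise real-analytic expanding transformation, by theorems of Buzzi~\cite{Buzzi00} and Tsujii~\cite{Tsujii00a}.

Finite smoothness is not enough.
For each \(r<\infty\), Tsujii~\cite{Tsujii00b} found a piecewise \(\cC^r\) expanding transformation of a planar domain with an open set of orbits which equidistribute on a single point.
Buzzi~\cite{Buzzi01} then gave, for each \(r<\infty\), examples with no a.c.i.p.\ and examples with infinitely many.
This leaves one natural class undecided.

\begin{question}
Does every piecewise \(\cC^\infty\) expanding transformation of the square have an a.c.i.p.?
\end{question}

We know of no answer in the literature.
There is a reason to expect a positive one, since pathologies which occur for every finite \(r\) often disappear at \(r=\infty\).
For instance, \(\cC^r\) diffeomorphisms can fail to have a measure of maximal entropy~\cite{Misiurewicz73} but \(\cC^\infty\) diffeomorphisms cannot~\cite{Newhouse89}.
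Nevertheless, Theorem~\ref{thm:none} shows that the answer is negative, even when the pieces are rectangles.

The mechanism has a parallel in work of Butterley, Canestrari \& Jain~\cite{BCJ23} on interval transformations.
They observed that, when a discontinuity has an infinite orbit, the transfer operator moves jumps along that orbit as a weighted shift.
This yields eigenvectors of the dual operator, and hence essential spectrum which, unlike that of Markov systems, no amount of smoothness removes.
For an expanding interval transformation the weights are inverse derivatives and so the shift is contracting.
In the plane we can place the infinite orbit \emph{inside} a line of discontinuity and arrange that the contributions from the two sides add up at every step.
The weight of the shift then exceeds one, and the shift carries all the mass away.
The step at time \(n\) needs an exponentially small modification of the branches.
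The orbit is chosen so that its points are only subexponentially close to each other, and this leaves room to make all the modifications in a \(\cC^\infty\) way.

The other half of the one-dimensional theory raises a second question.

\begin{question}
Does every piecewise \(\cC^\infty\) expanding transformation of the square have at most finitely many ergodic a.c.i.p.s?
\end{question}

Theorem~\ref{thm:many} shows that this fails too, and that it fails arbitrarily close to a piecewise affine transformation.

\section{Results}
\label{sec:results}

Let \(Q=[0,1]\times[-\frac12,\frac12]\) and let \(m\) denote Lebesgue measure on \(Q\).
We call \(T\) a \emph{\(\cC^\infty\) piecewise expanding transformation} of \(Q\) if there are \(\theta>1\) and a finite family \(\Omega\) of disjoint open rectangles, whose closures cover \(Q\), with the following property.
Each \(U\in\Omega\) is mapped into \(Q\), and \(T|_U\) extends to a \(\cC^\infty\) diffeomorphism on a neighbourhood of \(\overline U\) which satisfies \(\abs{DT\,v}\ge\theta\abs{v}\) for all tangent vectors \(v\).\footnote{The works cited above allow curved pieces. Insisting on rectangles only makes the examples stronger.}
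These extensions are the \emph{branches} of \(T\).
Preimages of null sets are null, so almost every orbit avoids the boundaries of the rectangles.
We only consider such orbits.

\begin{theorem}
\label{thm:none}
There exists a \(\cC^\infty\) piecewise expanding transformation \(T\) of \(Q\) which has no a.c.i.p.
Moreover there are pairwise disjoint open parallelograms \(R_0,R_1,\ldots\), with diameters tending to zero, such that:
\begin{enumerate}
\item The line \(y=0\) cuts \(R_n\) into two halves and \(T\) maps each half affinely onto \(R_{n+1}\);
\item Almost every point of \(Q\) has an iterate in \(\bigcup_n R_n\).
\end{enumerate}
The branches of \(T\) can be chosen in a Gevrey class.\footnote{That is, for some \(C,s>1\), the derivatives of order \(j\) are bounded by \(C^{j+1}(j!)^s\) for all \(j\).}
\end{theorem}

\noindent
Section~\ref{sec:fold} describes the local construction, Section~\ref{sec:orbits} supplies the orbits along which it is carried out, and Section~\ref{sec:typical} completes the proof.

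Defeating expansion by cutting a small open set and stacking the pieces is the idea of Tsujii~\cite{Tsujii00b}, which was developed by Buzzi~\cite{Buzzi01}.
These are the closest earlier results.
What is new here is the use of a subexponentially isolated infinite orbit to make the stacking infinitely smooth.
Since almost every point follows that one orbit, its statistics become the statistics of the system.

\begin{theorem}
\label{thm:stats}
The \(\cC^\infty\) transformation of Theorem~\ref{thm:none} can be chosen to have either one of the following properties.
\begin{enumerate}
\item For almost every \(z\), the measures \(\frac1N\sum_{t<N}\delta_{T^tz}\) converge to the Dirac mass at \((0,0)\).
\item There is \(\psi\in\cC^\infty(Q)\) such that \(\frac1N\sum_{t<N}\psi(T^tz)\) diverges for almost every \(z\). In particular \(T\) has no physical measure.
\end{enumerate}
\end{theorem}

\noindent
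This is also proved in Section~\ref{sec:typical}.
Prescribing the statistics of a wandering domain by small perturbations along an itinerary is familiar from surface diffeomorphisms with homoclinic tangencies (Colli \& Vargas~\cite{CV01}, Kiriki \& Soma~\cite{KS17}).

Replacing the infinite orbit by infinitely many periodic ones gives the opposite behaviour.

\begin{theorem}
\label{thm:many}
There are \(\cC^\infty\) piecewise expanding transformations \(T_\delta\), \(0\le\delta\le\delta_0\), on a common partition of \(Q\) into eight rectangles, such that:
\begin{enumerate}
\item \(T_0\) is piecewise affine and the branches of \(T_\delta\) converge to those of \(T_0\) in \(\cC^\infty\) as \(\delta\to0\);
\item For \(\delta>0\), \(T_\delta\) has infinitely many ergodic a.c.i.p.s.
\end{enumerate}
\end{theorem}

\noindent
The proof is in Section~\ref{sec:many}.

Our last result concerns the transfer operator \(\cL:L^1(Q)\to L^1(Q)\), which is defined by \(\int\psi\cdot\cL\varphi\,dm=\int\psi\circ T\cdot\varphi\,dm\) for all bounded \(\psi\).
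The essential spectrum caused by discontinuities was studied on the interval in~\cite{BCJ23} and on surfaces in~\cite{BCC}.
In our example it rules out a spectral gap on every space of functions.

\begin{theorem}
\label{thm:spectrum}
Let \(T\) be one of the transformations constructed for Theorem~\ref{thm:none}.
Let \(\fB\supseteq\cC^\infty(Q)\) be a Banach space, continuously included in \(L^1(Q)\), on which \(\cL\) is bounded.
Then every point of the unit circle is an eigenvalue of \(\cL^*:\fB^*\to\fB^*\) and the essential spectral radius of \(\cL:\fB\to\fB\) is at least \(1\).
If \(\fB\) is continuously included in \(L^\infty(Q)\) then this radius is at least \(25/21\).
\end{theorem}

\noindent
The short proof is in Section~\ref{sec:spectrum}.

\begin{remark}[Higher dimension]
Taking products with the doubling map gives a \(\cC^\infty\) example without a.c.i.p.\ in every dimension \(d\ge2\), because an a.c.i.p.\ of the product would project to an a.c.i.p.\ of \(T\).
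\end{remark}

\begin{remark}[Regularity]
By~\cite{Buzzi00,Tsujii00a}, the branches in Theorem~\ref{thm:none} cannot be real-analytic.
The Gevrey exponent which we obtain is large, and we do not decide whether examples exist in every Gevrey class.
\end{remark}

\section{Folding along an orbit}
\label{sec:fold}

Throughout this section \(\lambda\in[\frac75,\sqrt2]\) and \(\mu\in[\frac65,\sqrt2]\) are fixed.
Let
\[
f(x)=\lambda x \bmod 1,\qquad
\Gamma=\{0,\lambda^{-1},1\},\qquad
S=[0,1]\times[-\tfrac14,\tfrac14].
\]
We will perturb the map \((x,y)\mapsto(f(x),\mu y)\) on the strip \(S\).

Suppose that we are given a countable set \(\cN\), a map \(n\mapsto n^+\) of \(\cN\) to itself, points \(p_n\in(0,1)\) with \(f(p_n)=p_{n^+}\), and numbers \(d_n>0\) such that
\begin{equation}
\label{eq:isolated}
\abs{p_n-q}\ge d_n\quad\text{whenever \(q\in\Gamma\) or \(q=p_k\) with \(k\neq n\).}
\end{equation}
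Suppose also that \(r_n>0\), \(a_n>0\) and \(h_n\ne0\) satisfy
\begin{equation}
\label{eq:scales}
4r_n\le\min\{d_n,d_{n^+}\},\qquad
a_{n^+}=\frac{\lambda}{\sqrt2}\,a_n,\qquad
h_{n^+}=-\frac{\mu}{\sqrt2}\,h_n,
\end{equation}
and
\begin{equation}
\label{eq:theta}
\Theta_j:=\sum_{n\in\cN}\Big(a_n+\frac{\abs{h_n}}{a_n}\Big)r_n^{-j}<\infty
\quad\text{for every \(j\ge1\).}
\end{equation}
Define
\[
I_n=[p_n-r_n,p_n+r_n],\qquad Z_n=(p_n-2r_n,p_n+2r_n),\qquad Z=\bigcup_n Z_n.
\]
By~\eqref{eq:isolated} and~\eqref{eq:scales} the intervals \(Z_n\) are disjoint from each other and from \(\Gamma\).
Fix a \(\cC^\infty\) function \(\chi:\bR\to[0,1]\), equal to \(1\) on \([-1,1]\) and supported in \((-2,2)\).
Put \(\chi_n(x)=\chi((x-p_n)/r_n)\) and
\[
\xi(x)=\sum_n\sgn(h_n)\,a_{n^+}\,\chi_n(x),\qquad
\eta(x)=\sum_n\frac{h_{n^+}}{a_n}\,(x-p_n)\,\chi_n(x).
\]
Both functions vanish outside \(Z\).
The transformation is defined on \(S\) by
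\begin{equation}
\label{eq:T}
T(x,y)=\big(f(x)-\sgn(y)\,\xi(x),\ \mu y+\eta(x)\big).
\end{equation}
The lines \(x=\lambda^{-1}\) and \(y=0\) cut \(S\) into four rectangles.
On each of them \(T\) coincides with one of the maps
\begin{equation}
\label{eq:branches}
F_{i,\varepsilon}(x,y)=\big(\lambda x-i-\varepsilon\,\xi(x),\ \mu y+\eta(x)\big),
\quad i\in\{0,1\},\ \varepsilon\in\{-1,0,1\}.
\end{equation}
The value \(\varepsilon=0\) will be convenient at points where \(\xi\) vanishes.

\begin{lemma}
\label{lem:smooth}
The functions \(\xi,\eta\) are \(\cC^\infty\) on \(\bR\), with \(\cC^j\) norms at most \(C_j\Theta_j\), where \(C_j\) depends only on \(j\) and \(\chi\).
There is \(\epsilon_0>0\), depending only on \(\chi\), such that the following hold if \(\Theta_1\le\epsilon_0\).
\begin{enumerate}
\item \(a_n\le r_n/100\) and \(\abs{h_n}<1/4\) for all \(n\).
\item Each \(F_{i,\varepsilon}\) is a diffeomorphism of \(\bR^2\) which expands all tangent vectors by a factor of at least \(1.18\) and whose Jacobian is at least \(1.66\).
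\item \(T(S)\subseteq Q\).
\end{enumerate}
\end{lemma}

\begin{proof}
We have \(a_{n^+}\le a_n\), \(\abs{h_{n^+}}\le\abs{h_n}\) and \(r_n\le1\).
The \(n\)th term of either series therefore has \(\cC^j\) norm at most \(C_j(a_n+\abs{h_n}/a_n)r_n^{-j}\).
By~\eqref{eq:theta} both series converge in every \(\cC^j\).

Choose \(\epsilon_0\le1/100\) so small that \(\abs{\xi},\abs{\xi'},\abs{\eta},\abs{\eta'}\le1/100\).
Then (1) is immediate from~\eqref{eq:theta}.
The first coordinate of \(F_{i,\varepsilon}\) is a diffeomorphism of the \(x\)-axis and the second is affine in \(y\), so \(F_{i,\varepsilon}\) is a diffeomorphism.
Its derivative is triangular and differs from \(\operatorname{diag}(\lambda,\mu)\) by at most \(1/50\) in norm.
Its Jacobian is at least \(1.39\cdot1.2\).
This proves (2).

For (3), the second coordinate of \(T(x,y)\) has modulus at most \(\sqrt2/4+1/100<1/2\).
If \(x\notin Z\) then the first coordinate is \(f(x)\).
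If \(x\in Z_n\) then its distance from \(p_{n^+}\) is at most \(2\lambda r_n+a_n<3r_n<d_{n^+}\), so it belongs to \((0,1)\).
\end{proof}

From now on we assume that \(\Theta_1\le\epsilon_0\).
Near \((p_n,0)\) we use the affine coordinates
\[
\Phi_n(s,u)=\big(p_n+a_n(s+\sqrt2\,u),\ h_nu\big),
\]
and we set \(R_n=\Phi_n\big((-1,1)^2\big)\).
Lemma~\ref{lem:smooth}(1) gives \(R_n\subset I_n\times[-\frac14,\frac14]\), so these parallelograms are pairwise disjoint.
Let
\[
g(u)=2u-\sgn(u),\qquad G(s,u)=(g(u),s).
\]
On \((-1,1)\) the map \(g\) is the doubling map, and \(G^2(s,u)=(g(s),g(u))\).

\begin{lemma}
\label{lem:fold}
If \(u\neq0\) and \(\Phi_n(s,u)\in I_n\times[-\frac14,\frac14]\) then
\[
T\circ\Phi_n(s,u)=\Phi_{n^+}\circ G(s,u).
\]
In particular \(T\) maps each half of \(R_n\) affinely onto \(R_{n^+}\).
\end{lemma}

\begin{proof}
Write \((x,y)=\Phi_n(s,u)\) and \((x',y')=T(x,y)\).
We have \(\chi_n(x)=1\), \(f(x)=p_{n^+}+\lambda(x-p_n)\) and \(\sgn(y)\sgn(h_n)=\sgn(u)\).
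By~\eqref{eq:scales},
\[
\begin{aligned}
x'&=p_{n^+}+\lambda a_n(s+\sqrt2\,u)-\sgn(u)\,a_{n^+}
   =p_{n^+}+a_{n^+}\big(g(u)+\sqrt2\,s\big),\\
y'&=\mu h_nu+h_{n^+}(s+\sqrt2\,u)=h_{n^+}s.
\end{aligned}
\]
This is \(\Phi_{n^+}(g(u),s)\).
Finally, \(G\) maps each of the sets \((-1,1)\times(0,1)\) and \((-1,1)\times(-1,0)\) affinely onto \((-1,1)^2\).
\end{proof}

The Jacobian of \(T\) on \(R_n\) is \(\lambda\mu\).
Consequently, however \(T\) is defined outside \(S\), the transfer operator acts on the indicators of the parallelograms as a weighted shift:
\begin{equation}
\label{eq:shift}
\cL\one_{R_n}=\frac{2}{\lambda\mu}\,\one_{R_{n^+}}.
\end{equation}

\section{Isolated orbits}
\label{sec:orbits}

We now look for orbits of \(f\) which satisfy~\eqref{eq:isolated} with large \(d_n\).
Let \(K=100\).
Call a sequence \(w=(w_j)_{j\ge1}\) of zeros and ones \emph{sparse} if the positions of any two ones differ by at least \(K\).
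For such a sequence let \(\pi(w)=\sum_jw_j\lambda^{-j}\), and let \(\sigma\) denote the left shift.

\begin{lemma}
\label{lem:coding}
Let \(w,w'\) be sparse.
\begin{enumerate}
\item \(\pi(w)<0.72\) and \(f(\pi(w))=\pi(\sigma w)\). Moreover \(\pi(w)\ge\lambda^{-1}\) if and only if \(w_1=1\).
\item If \(w\) and \(w'\) differ within the first \(\ell\) places then \(\abs{\pi(w)-\pi(w')}\ge\lambda^{-\ell}/4\).
\item If \(w\) has two ones within the first \(\ell\) places then \(\pi(w)\) is at distance at least \(\lambda^{-\ell}/4\) from \(\Gamma\).
\end{enumerate}
\end{lemma}

\begin{proof}
We have \(\pi(w)\le\lambda^{-1}/(1-\lambda^{-K})<0.72\) and \(\lambda\pi(w)=w_1+\pi(\sigma w)\), which gives (1).
If the first difference is at place \(j\le\ell\), say \(w_j=1\) and \(w'_j=0\), then
\[
\pi(w)-\pi(w')=\lambda^{-j}\big(1+\pi(\sigma^jw)-\pi(\sigma^jw')\big)\ge0.28\,\lambda^{-j}.
\]
For (3), apply (2) to \(0=\pi(000\cdots)\) and to \(\lambda^{-1}=\pi(100\cdots)\), and note that \(1-\pi(w)>0.28\).
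\end{proof}

Take \(\cN=\bN_0\), \(n^+=n+1\) and \(p_n=\pi(\sigma^nw)\).
We call a sparse sequence \(w\) \emph{isolated} if~\eqref{eq:isolated} holds with a decreasing sequence \((d_n)\) such that, for some \(D\ge1\),
\begin{equation}
\label{eq:subexp}
d_n\le D\,d_{n+1}\quad\text{for all \(n\)},\qquad \lim_{n\to\infty}\tfrac1n\log d_n=0.
\end{equation}

\begin{lemma}
\label{lem:examples}
The following sequences are isolated.
\begin{enumerate}
\item \(w=W_{K+1}W_{K+2}\cdots\), where \(W_k=10^{k-1}(10^{K-1})^{j_k}\) and the exponents \(j_k\in\{0,k\}\) are arbitrary.
\item \(w=V_1V_2\cdots\), where \(V_k\) consists of \(10^{K+1}\) followed by the binary digits of \(k\), with \(0\) written as \(10^{K-1}\) and \(1\) written as \(10^{K}\).
\end{enumerate}
In case (2) one can take \(d_n=(n+2)^{-b}/4\) for some \(b>0\).
\end{lemma}

\begin{proof}
Both sequences are sparse.
Suppose that the word \(w_{n+1}\cdots w_{n+\ell}\) contains two ones and occurs at no other position of \(w\).
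Then Lemma~\ref{lem:coding} shows that~\eqref{eq:isolated} holds at \(n\) with any \(d_n\le\lambda^{-\ell}/4\).

In case (1) the word \(10^{k}1\) occurs exactly once for each \(k\ge K\), namely at the start of \(W_{k+1}\).
If position \(n+1\) lies in \(W_k\), we may therefore take
\(\ell\le\abs{W_k}+k+2\le(K+3)k\).
Also \(n\ge\sum_{K<i<k}i\ge(k-K-1)^2/2\).
Hence \(\ell\le b\sqrt{n+1}\) for a constant \(b\), and \(d_n=\lambda^{-b\sqrt{n+1}}/4\) satisfies~\eqref{eq:subexp}.

In case (2) the word \(10^{K+1}1\) occurs exactly at the starts of the blocks, so \(V_k10^{K+1}1\) occurs exactly once for each \(k\).
If position \(n+1\) lies in \(V_k\), then \(k\le n+1\) and we may take \(\ell\le\abs{V_k}+\abs{V_{k+1}}+K+3\).
This is at most a constant times \(\log(n+2)\).
\end{proof}

\section{Typical orbits}
\label{sec:typical}

In this section we prove Theorems~\ref{thm:none} and~\ref{thm:stats}.
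Fix \(\lambda=\frac75\), \(\mu=\frac65\) and an isolated sequence \(w\), together with its \(p_n\), \(d_n\) and \(D\).
Let \(M\) be a large integer.
It is an absolute constant which will be chosen in Lemma~\ref{lem:count}.
Set
\[
\kappa=\frac{1}{4D\,(3D/2)^{M+3}},\qquad
r_n=\kappa d_n,\qquad
a_n=\delta\Big(\frac{\lambda}{\sqrt2}\Big)^n,\qquad
h_n=\delta^2\Big(-\frac{\mu}{\sqrt2}\Big)^n.
\]
Then~\eqref{eq:scales} holds.
Both \(a_n\) and \(\abs{h_n}/a_n=\delta(6/7)^n\) decay exponentially, whereas \(r_n\) decays subexponentially.
Hence each \(\Theta_j\) is finite and proportional to \(\delta\).
We fix \(\delta>0\) so that \(\Theta_1\le\epsilon_0\) and we define \(T\) on \(S\) by~\eqref{eq:T}.

Divide the two rectangles which form \(Q\setminus S\) into finitely many equal squares.
Take them so small that a square of twice the size fits inside \(R_0\), and let \(T\) map each of them into \(R_0\) by a homothety of ratio \(2\).
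By Lemma~\ref{lem:smooth}, \(T\) is a \(\cC^\infty\) piecewise expanding transformation of \(Q\).
By Lemma~\ref{lem:fold}, it has property (1) of Theorem~\ref{thm:none}.

An orbit which leaves \(S\) enters \(R_0\) at the next step.
To obtain property (2) we must therefore show that
\[
X=\Big\{z\in Q: T^tz\in S\setminus\textstyle\bigcup_nR_n\ \text{ for all } t\ge0\Big\}
\]
is a null set.
We do this by counting itineraries.
For \(z\in X\) write \(T^tz=(x_t,y_t)\).

\subsection{Episodes}
An orbit which comes near some \(p_n\) follows the points \(p_{n+t}\) for a while.
The next lemma shows that it then avoids the perturbation for a long time.

\begin{lemma}
\label{lem:episode}
Suppose that \(z\in X\) and \(x_0\in Z_n\).
Let \(L\in\bN_0\cup\{\infty\}\) be the first time \(t\) at which \(x_t\notin I_{n+t}\).
If \(L\) is finite then \(x_t\notin Z\) for \(L+3\le t<L+3+M\).
\end{lemma}

\begin{proof}
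Let \(e_t=\abs{x_t-p_{n+t}}\) and suppose that \(e_t\le d_{n+t}/2\) for some \(t\).
For \(k\ne n+t\), \eqref{eq:isolated} gives \(\abs{p_k-p_{n+t}}\ge\max\{d_k,d_{n+t}\}\), and so \(\abs{x_t-p_k}\ge d_k/2\ge2r_k\).
Thus \(x_t\) belongs to no \(Z_k\) other than possibly \(Z_{n+t}\).
Moreover \(f\) is affine between \(x_t\) and \(p_{n+t}\).
It follows that
\begin{equation}
\label{eq:drift}
\abs{e_{t+1}-\tfrac75e_t}\le a_{n+t+1}\le r_{n+t}/100.
\end{equation}

If \(L=0\) then \(e_L<2r_n\), and if \(L\geq 1\) we can apply~\eqref{eq:drift} with \(t=L-1\).
In both cases \(r_{n+L}<e_L\le2Dr_{n+L}\).
As long as \(r_{n+t}<e_t\le d_{n+t}/2\), \eqref{eq:drift} gives \(\frac43e_t\le e_{t+1}\le\frac32e_t\).
Since \((r_k)\) is decreasing, induction on \(j\) shows that, for \(0\le j\le M+3\),
\[
\big(\tfrac43\big)^jr_{n+L}<e_{L+j}\le2D\big(\tfrac32\big)^jr_{n+L}
\le2D\kappa\big(\tfrac{3D}2\big)^jd_{n+L+j}\le\tfrac12d_{n+L+j}.
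\]
The upper bound keeps \(x_{L+j}\) out of \(Z_k\) for \(k\ne n+L+j\).
For \(j\ge3\) we have \((4/3)^j>2\), so the lower bound keeps it out of \(Z_{n+L+j}\).
\end{proof}

We use this to divide up the times of an orbit in \(X\).
Let \(t_0\) be the first time with \(x_{t_0}\in Z\), and let \(L\) be given by Lemma~\ref{lem:episode} for the point \(T^{t_0}z\).
The interval \([t_0,t_0+L+3)\) is the first \emph{episode}.
The next episode starts at the first subsequent visit to \(Z\), and so on.
Times which belong to no episode are called \emph{free}.
At a free time \(x_t\notin Z\), and consecutive episodes are separated by at least \(M\) free times.

\subsection{Counting codes}
For \(z\in X\) let \(i_t=0\) if \(x_t<\lambda^{-1}\) and \(i_t=1\) otherwise.
Let \(\varepsilon_t=0\) if \(t\) is free and \(\varepsilon_t=\sgn(y_t)\) otherwise.
The \emph{code} of length \(N\) of \(z\) is the word \((i_t,\varepsilon_t)_{0\le t<N}\).
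Since \(\xi(x_t)=0\) at free times, in the notation of~\eqref{eq:branches} we have
\begin{equation}
\label{eq:code}
T^Nz=F_{i_{N-1},\varepsilon_{N-1}}\circ\cdots\circ F_{i_0,\varepsilon_0}(z).
\end{equation}

\begin{lemma}
\label{lem:pieces}
There is an absolute constant \(C\geq 1\) with the following property.
Among all points of \(X\), at most \(C\cdot1.5^\ell\) different words \((i_t,\varepsilon_t)\) are seen during \(\ell\) consecutive free times.
The same bound holds for the words seen during the first \(\ell\) times of an episode.
\end{lemma}

\begin{proof}
At a free time \(\varepsilon_t=0\) and \(x_{t+1}=f(x_t)\).
If \(x\ge\frac57\) then \(f(x)\le\frac25\) and \(f^2(x)\le\frac{14}{25}<\frac57\).
Hence any two ones in the word \((i_t)\) are separated by at least two zeros.
The number \(b_\ell\) of such words satisfies \(b_\ell\le b_{\ell-1}+b_{\ell-3}\).
Since \(1.5^2+1<1.5^3\), the first claim follows.

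Now consider the first \(\ell\) times of an episode, where we may assume \(\ell>3\).
Shift time so that the episode starts at \(0\), with \(x_0\in Z_n\).
The last three symbols can be chosen in at most \(4^3\) ways.
For \(t<\ell-3\) we have \(x_t\in I_{n+t}\), and so \(i_t=w_{n+t+1}\).
As \(w\) is sparse, these digits can be chosen in at most \((K+1)^{\lceil\ell/K\rceil}\) ways.

It remains to count the signs.
Write \((x_0,y_0)=\Phi_n(s,u)\).
By Lemma~\ref{lem:fold}, \((x_t,y_t)=\Phi_{n+t}(G^t(s,u))\) for \(t<\ell-3\).
In this range of times,
\[
y_{2k}=h_{n+2k}\,g^k(u),\qquad y_{2k+1}=h_{n+2k+1}\,g^k(s).
\]
Since \((x_0,y_0)\notin R_n\), either \(\abs{u}\ge1\) or \(\abs{s}\ge1\).
The map \(g\) preserves both \([1,\infty)\) and \((-\infty,-1]\), and \(h_k\) has the same sign as \(h_{k+2}\).
Therefore \(\varepsilon_t\) is constant along the even times or constant along the odd times.
This leaves at most \(4\cdot2^{\lceil\ell/2\rceil}\) possibilities, whatever the value of \(n\).
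The second claim follows because \(\sqrt2\cdot101^{1/100}<1.5\).
\end{proof}

\begin{lemma}
\label{lem:count}
If \(M\) is large enough then \(m(X)=0\).
\end{lemma}

\begin{proof}
Episodes and maximal free intervals alternate, and they split \([0,N)\) into at most \(k=\lfloor2N/M\rfloor+3\) intervals.
By Lemma~\ref{lem:pieces}, the number of codes of length \(N\) is at most
\[
2\sum_{j<k}\binom Nj\cdot C^k\cdot1.5^N.
\]
The exponential growth rate in \(N\) of the factor in front of \(1.5^N\) tends to zero as \(M\to\infty\).
We fix \(M\) so large that there are at most \(1.6^N\) codes for all large \(N\).
This choice depends only on \(C\).

By~\eqref{eq:code} and Lemma~\ref{lem:smooth}(2), the points with a given code are mapped into \(Q\) by a single diffeomorphism with Jacobian at least \(1.66^N\).
So they form a set of measure at most \(1.66^{-N}\).
Hence \(m(X)\le(1.6/1.66)^N\) for all large \(N\).
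\end{proof}

\subsection{Conclusion}
We have established property (2) of Theorem~\ref{thm:none}.
For almost every \(z\) we can thus define
\[
\tau(z)=n-t\in\bZ,\qquad\text{where } T^tz\in R_n.
\]
This does not depend on the choice of \(t\), because the \(R_n\) are disjoint and \(T\) maps \(R_n\) to \(R_{n+1}\).
By construction,
\begin{equation}
\label{eq:clock}
\tau\circ T=\tau+1\quad\text{almost everywhere.}
\end{equation}
An a.c.i.p.\ would give the same mass to each of the sets \(\{\tau=j\}\), \(j\in\bZ\).
These sets partition \(Q\) up to a null set, so no a.c.i.p.\ exists.

For Gevrey branches, use the sequence of Lemma~\ref{lem:examples}(2).
Choose \(\chi\) in the Gevrey class of exponent \(2\), so that \(x\chi(x)\) is in this class too.
The terms of \(\xi\) have disjoint supports, as do those of \(\eta\).
Writing \(\alpha=\lambda/\sqrt2\in(\frac67,1)\), we obtain constants \(A,A'\) such that, for all \(j\),
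\[
\|\xi^{(j)}\|_{L^\infty}+\|\eta^{(j)}\|_{L^\infty}
\le A^{j+1}(j!)^2\,\sup_{n}\alpha^n(n+2)^{bj}
\le (A')^{j+1}(j!)^{2+b}.
\]
This completes the proof of Theorem~\ref{thm:none}.

We turn to Theorem~\ref{thm:stats}.
For almost every \(z\) we have \(T^tz\in R_{\tau(z)+t}\) for all large \(t\).
The set \(R_n\) contains \((p_n,0)\) and its diameter tends to zero.
So, for almost every \(z\) and every continuous \(\psi\),
\[
\frac1N\sum_{t<N}\psi(T^tz)-\frac1N\sum_{n<N}\psi(p_n,0)\longrightarrow0.
\]

For (1), use the sequence of Lemma~\ref{lem:examples}(1) with every \(j_k=0\).
The ones have density zero in \(w\).
For each \(\ell\), it follows that \(p_n<\lambda^{-\ell}\) for a set of \(n\) of density one.
Hence the averages converge to \(\psi(0,0)\).

For (2), let \(j_k=0\) and \(j_k=k\) on alternate ranges of \(k\).
The proportion of ones in \(W_k\) is \(1/k\) in the first case and more than \(1/(K+1)\) in the second.
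If the ranges grow fast enough, the ones in \(w\) have lower density \(0\) and upper density at least \(1/(K+1)\).
Take \(\psi\in\cC^\infty(Q)\) equal to \(0\) for \(x\le0.6\) and to \(1\) for \(x\ge0.7\).
Lemma~\ref{lem:coding}(1) gives \(\psi(p_n,0)=w_{n+1}\), so the averages diverge.
This completes the proof of Theorem~\ref{thm:stats}.

\section{Infinitely many measures}
\label{sec:many}

Here we prove Theorem~\ref{thm:many}.
Take \(\lambda=\mu=\sqrt2\), so that the weight in~\eqref{eq:shift} equals one.
Let \(\cN\) consist of the pairs \((k,i)\), where \(k\ge K\) is even and \(i\in\bZ/k\bZ\), and let \((k,i)^+=(k,i+1)\).
Define
\[
p_{k,i}=\pi\big(\sigma^i(10^{k-1})^\infty\big).
\]
The first \(2k\) symbols of this sequence contain two ones, and they determine both \(k\) and \(i\).
By Lemma~\ref{lem:coding}, \eqref{eq:isolated} holds with \(d_{k,i}=2^{-k-2}\).
For \(\delta>0\) let
\[
r_{k,i}=2^{-k-4},\qquad a_{k,i}=\delta\,2^{-k^2},\qquad h_{k,i}=(-1)^ia_{k,i}^2 .
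\]
The sign is well defined because \(k\) is even.
Then~\eqref{eq:scales} holds and
\[
\Theta_j=2\delta\sum_kk\,2^{-k^2+j(k+4)}<\infty.
\]
Choose \(\delta_0\) so that \(\Theta_1\le\epsilon_0\) for \(\delta\le\delta_0\).
On \(S\) define \(T_\delta\) by~\eqref{eq:T}, with \(\xi=\eta=0\) when \(\delta=0\).
On the four rectangles into which the line \(x=\lambda^{-1}\) divides \(Q\setminus S\), put
\[
T_\delta(x,y)=\big(f(x),\,4y-\tfrac32\sgn(y)\big).
\]
Lemma~\ref{lem:smooth} shows that \(T_\delta\) is \(\cC^\infty\) piecewise expanding.
It also gives statement (1) of the theorem, since each \(\Theta_j\) is proportional to \(\delta\).

\begin{lemma}
For \(\delta>0\) and each even \(k\ge K\), normalised Lebesgue measure on \(\bigcup_iR_{k,i}\) is an ergodic a.c.i.p.\ of \(T_\delta\).
\end{lemma}

\begin{proof}
By~\eqref{eq:shift}, \(\cL\one_{R_{k,i}}=\one_{R_{k,i+1}}\), so the measure is invariant.
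By Lemma~\ref{lem:fold}, the first return map to \(R_{k,0}\) is affinely conjugate to \(G^k=g^{k/2}\times g^{k/2}\) on \((-1,1)^2\).
This product is ergodic because the doubling map is mixing.
\end{proof}

These measures are carried by pairwise disjoint sets, and Theorem~\ref{thm:many} follows.

\section{Essential spectrum}
\label{sec:spectrum}

We return to the transformation of Section~\ref{sec:typical} and prove Theorem~\ref{thm:spectrum}.
We use one standard fact~\cite[Theorem 4.3.18]{Davies07}: a point of the spectrum of a bounded operator, whose modulus exceeds the essential spectral radius, is an isolated point of the spectrum and is an eigenvalue.

As in~\cite{BCJ23}, the shift provides eigenvectors of the dual operator.
For \(\abs\zeta=1\) let
\[
\ell_\zeta(\varphi)=\int\zeta^{\tau}\varphi\,dm.
\]
This functional is continuous on \(L^1(Q)\) and hence on \(\fB\).
It is non-zero on \(\fB\) because \(\cC^\infty(Q)\) is dense in \(L^1(Q)\).
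By~\eqref{eq:clock},
\[
\ell_\zeta(\cL\varphi)=\int\zeta^{\tau\circ T}\varphi\,dm=\zeta\,\ell_\zeta(\varphi).
\]
So every point of the unit circle is an eigenvalue of \(\cL^*\) and belongs to the spectrum of \(\cL\).
None of these points is isolated, and hence the essential spectral radius is at least \(1\).

Suppose finally that \(\fB\) is continuously included in \(L^\infty(Q)\).
Since \(2/(\lambda\mu)=25/21\), positivity of \(\cL\) and~\eqref{eq:shift} give
\[
\norm{\cL^n1}_{L^\infty}\ge\norm{\cL^n\one_{R_0}}_{L^\infty}=(25/21)^n.
\]
The spectral radius of \(\cL\) on \(\fB\) is therefore at least \(25/21\).
If the essential spectral radius were smaller than \(25/21\), then \(\cL\) would have an eigenvalue of modulus greater than one with an eigenfunction in \(\fB\subseteq L^1(Q)\).
This is impossible because \(\cL\) does not increase the \(L^1\) norm, and Theorem~\ref{thm:spectrum} is proved.

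\end{document}
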